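\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs,slashed}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\Hi}{\mathscr{H}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\ns}{\slashed{\nabla}}
\newcommand{\tn}{|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title[Nonlinear Instability of the Kerr-AdS Black Hole]{Nonlinear Instability of the \\ Superradiant Kerr-Anti-de Sitter Black Hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

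\begin{abstract}
We prove that every non-extreme Kerr-anti-de Sitter black hole which violates the Hawking-Reall bound is a nonlinearly unstable solution of the four-dimensional Einstein vacuum equations with reflecting boundary conditions.
\end{abstract}

\tableofcontents

\section{Introduction}
We prove that rapidly rotating black holes in anti-de Sitter (AdS) space are unstable for the full Einstein vacuum equations in four dimensions. The cosmological constant is normalized so that these equations read
\[ \Ric(g)=-3g . \]
The boundary condition is the reflecting one, in which the conformal metric at infinity is held fixed. Let $g$ be a Kerr-AdS metric with mass parameter $M$, rotation parameter $0<a<1$ and event horizon $r=r_+$. Relative to a static frame at infinity, the horizon rotates with angular velocity $\Omega=a(1+r_+^2)/(r_+^2+a^2)$. The {\em Hawking-Reall bound} is the inequality $\Omega\leq 1$. It is violated precisely if
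\begin{equation}\label{HR}
r_+^2<a .
\end{equation}
We work in a region $r\geq r_0$ with $r_0$ slightly smaller than $r_+$, use a time function $\tau$ which is regular across the horizon, and set $x=1/r$ (see Section~\ref{secprelim}). To measure the deviation from the Kerr-AdS family independently of coordinates, we use the discriminant
\[ \mathcal S=I^3-27J^2 , \]
where $I$ and $J$ are the quadratic and cubic invariants of the self-dual Weyl tensor. This scalar vanishes identically for all Kerr-AdS metrics, because they have Petrov type~D.

\begin{Thm}\label{thmmain}
Let $g$ be a non-extreme Kerr-AdS metric satisfying \eqref{HR}. Then there are $\nu>0$ and a smooth solution $\tilde g$ of $\Ric(\tilde g)=-3\tilde g$ on $\{\tau\leq0,\ r\geq r_0\}$ with the following properties.
\begin{itemize}
\item[(i)] The metric $x^2\tilde g$ is smooth up to conformal infinity $x=0$, and it induces the same metric there as $x^2g$.
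\item[(ii)] For every $k$, all derivatives of $x^2(\tilde g-g)$ up to order $k$ are bounded by $C_k\,e^{\nu\tau}$, uniformly up to $x=0$.
\item[(iii)] There are a circle $\Gamma$ of constant $r>r_+$ and constant latitude, and a constant $c>0$, such that $\max_\Gamma|\mathcal S(\tilde g)|\geq c\,e^{2\nu\tau}$ for all $\tau\leq0$.
\end{itemize}
\end{Thm}
\noindent
Thus the black hole is not orbitally stable. By (ii), the data induced by $\tilde g$ at time $\tau=-T$ converge to the Kerr-AdS data in every $C^k$-norm as $T\to\infty$. By (iii), after time $T$ their evolution has reached $|\mathcal S|\geq c$, with $c$ independent of $T$. No symmetry is imposed on the perturbation, and no smallness is assumed of $M$, $a$ or $\Omega-1$.

The question behind this paper is whether superradiance can destabilize a rotating vacuum black hole. For vanishing cosmological constant and non-extreme rotation it cannot. Whiting \cite{Wh} excluded growing modes of the Teukolsky equation. Finster and Smoller \cite{FS} proved decay for each azimuthal mode, and they named superradiant wave packets and the nonlinear equations among the problems to be studied next. Quantitative decay was obtained in \cite{SRT,Mi}. Nonlinear stability was proved for small angular momentum in \cite{KS}, and in the whole non-extreme range by Hintz \cite{Hi} and Szeftel \cite{Sz}. For a positive cosmological constant see \cite{HV}.

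For a negative cosmological constant, amplified waves return from infinity, and an instability for $\Omega>1$ has been expected since the work of Hawking and Reall \cite{HR}. Growing gravitational modes were computed numerically in \cite{CDHLS}, using boundary conditions for the Teukolsky equation derived by Dias and Santos \cite{DS}, and their nonlinear evolution was simulated in \cite{CL}. The closest rigorous results concern linear equations. Dold \cite{Do}, adapting a method of Shlapentokh-Rothman \cite{SR}, constructed growing modes of the Klein-Gordon equation. Green, Hollands, Ishibashi and Wald \cite{GHIW} constructed gravitational perturbations of negative canonical energy, which rules out decay but does not give growth. Graf and Holzegel \cite{GH} proved mode stability results for the Teukolsky system. We know of no earlier proof that a Kerr-AdS black hole is nonlinearly unstable for the four-dimensional vacuum equations.

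The proof has three parts. First we construct a growing mode of the linearized equations with large azimuthal number. A WKB analysis of the radial Teukolsky equation locates its frequency, and an exact flux identity gives the sign of the imaginary part (Sections~\ref{secteuk} and~\ref{secmetric}).

Next we extend this mode to a solution of the nonlinear equations up to an error which decays faster than any exponential as $\tau\to-\infty$. The use of approximate solutions of high order goes back to Grenier \cite{Gr}, and solving from infinite time with exponentially decaying errors is familiar from \cite{DHR}. The difficulty is that we have no control of the other growing modes, physical or not. We therefore show that the linearized equations can be solved for conserved sources at {\em every} growing frequency, resonant or not (Sections~\ref{secres} and~\ref{secapprox}).

Finally we remove the error. Here we rely on Friedrich's conformal field equations \cite{Fr}. His gauge is built from conformal geodesics and is local in time. We replace it by a gauge tied to the approximate solution, in which the estimates are uniform on an infinite time interval (Sections~\ref{secconf} and~\ref{secproof}).

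\section{Preliminaries}\label{secprelim}
\subsection{The Kerr-AdS Geometry}
In Boyer-Lindquist coordinates $(t,r,\vartheta,\varphi)$ we set $p=a\cos\vartheta$, $U=r^2+p^2$, $\Xi=1-a^2$ and
\[ \Delta(r)=(r^2+a^2)(1+r^2)-2Mr,\qquad \Theta(p)=(a^2-p^2)(1-p^2). \]
The metric, of signature $(-,+,+,+)$, is given by
\begin{equation}\label{ginv}
Ug^{-1}=-\frac{\big((r^2+a^2)\partial_t+a\Xi\,\partial_\varphi\big)^2}{\Delta}+\Delta\,\partial_r^2
+\frac{\big((a^2-p^2)\partial_t+a\Xi\,\partial_\varphi\big)^2}{\Theta}+\Theta\,\partial_p^2 .
\end{equation}
The black hole is {\em non-extreme} if the largest zero $r_+>0$ of $\Delta$ is simple. Since $\Delta<(r^2+a^2)(1+r^2)$ and $(a^2-p^2)^2/\Theta\leq a^2$, the form $dt$ is timelike for $r>r_+$.

Let $\chi(r)$ be a cutoff which equals one near $r_+$ and is supported where $|\Delta|<r^2$. We introduce $\tau$ by $d\tau=dt+\chi\,((r^2+a^2)/\Delta-1)\,dr$, with $\tau=t$ for large $r$, and we replace $d\varphi$ by $d\varphi+\chi\,a\Xi\,dr/\Delta$. Near the horizon,
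\begin{equation}\label{ghor}
Ug^{-1}=\Delta\,\partial_r^2+2(r^2+a^2-\Delta)\,\partial_\tau\partial_r+2a\Xi\,\partial_\varphi\partial_r+\slashed g^{-1}+\partial_\tau\cdot W ,
\end{equation}
where $\slashed g$ is a fixed Riemannian metric on $S^2$ and the vector field $W$ is tangent to the level sets of $r$. We fix $r_0<r_+$ close to $r_+$ and work on $\R_\tau\times\Sigma$ with $\Sigma=[r_0,\infty)\times S^2$. There $d\tau$ is timelike. The boundary $r=r_0$ is spacelike and future-directed curves leave through it, so that it needs no boundary condition.

\subsection{Conformal Infinity}
The metric $\bar g=x^2g$ is smooth up to $\scri=\{x=0\}\simeq\R\times S^2$. The induced metric $\gamma_0$ is conformal to the Einstein cylinder, and $\partial_t$ is a unit timelike Killing field of $\gamma_0$.

Tensors are measured by their components in a stationary $g$-orthonormal frame. We write $v\in x^kC^\infty$ if these components are $x^k$ times functions smooth up to $\scri$. The frame derivatives are denoted collectively by $x\partial$. By {\em b-derivatives} we mean $x\partial_x$ and the derivatives along $\R\times S^2$. A tensor is {\em conormal of order $\alpha$} if all its b-derivatives are $O(x^\alpha)$.

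For large $r$, the metric $g_0$ obtained by setting $M=0$ satisfies $g-g_0\in x^3C^\infty$. It is AdS space with static time $t$ and static Killing field $\partial_t-a\partial_\varphi$, and the transformation to static coordinates is smooth up to $\scri$ (see \cite{HT}).

For any Einstein metric for which $x^2g$ is smooth up to $\scri$, the rescaled Weyl tensor $w=x^{-1}\,\mathrm{Weyl}(x^2g)$ is smooth. Let $e_0,\ldots,e_3$ be an orthonormal frame with $e_3$ normal to $\scri$. The {\em magnetic part} of $w$ consists of the components $w_{3ijk}$ with $i,j,k\neq3$. Dualizing in $j,k$ gives a symmetric trace-free tensor $\mathcal B$ on $\scri$, which is a constant multiple of the Cotton-York tensor of the boundary metric \cite{Fr}. Let $w_0,\ldots,w_4$ be the Newman-Penrose components of $w$ in the null frame $(e_0\pm e_3)/\sqrt2$, $(e_1\pm ie_2)/\sqrt2$. The trace-free part of $\mathcal B$ in the $e_1e_2$-plane vanishes if and only if
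\begin{equation}\label{bc}
w_4=\overline{w_0}\qquad\text{on }\scri .
\end{equation}

\subsection{The Linearized Equations}
We write $E(g)=\Ric(g)+3g$ and denote its linearization at Kerr-AdS by $E'$. We set
\[ L_2h=-\Box h-2R_{\mu\alpha\nu\beta}h^{\alpha\beta},\qquad L_1X=-\Box X+3X,\qquad \B h=\mathrm{div}\big(h-\tfrac12g\tr h\big). \]
These operators satisfy
\begin{equation}\label{ident}
2E'(h)=L_2h+\Lie_{\B h}\,g,\qquad \B L_2=L_1\B,\qquad \B\,\Lie_Xg=-L_1X .
\end{equation}
A {\em generalized mode of type $(z,m)$} is a finite sum $e^{z\tau}\sum_j\tau^jv_j$, where the $v_j$ are stationary and $\Lie_{\partial_\varphi}v_j=imv_j$. If only $j=0$ occurs, we speak of a {\em mode}.

\begin{Lemma}\label{lemmaFG}
Let $v$ be a generalized mode which is conormal of some order $\alpha>0$ and satisfies $E'(v)\in x^6C^\infty$. Then $v-\Lie_Xg\in x^3C^\infty$ for a vector field $X$ which is a generalized mode of the same type.
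\end{Lemma}
\begin{proof}
We may assume $\alpha<1$. Near $\scri$ we use Fefferman-Graham coordinates adapted to the symmetries. Keeping the name $x$ for the new defining function, we have $g=x^{-2}(dx^2+\gamma_x)$ with $\gamma_x=\gamma_0+O(x^2)$. For $X=xf\partial_x+Y$ with $Y$ tangential,
\begin{equation}\label{gaugebd}
(x^2\Lie_Xg)_{xx}=2x\partial_xf,\qquad (x^2\Lie_Xg)_{xi}=x\partial_if+\gamma_{ij}\partial_xY^j .
\end{equation}
Integrating from $x=0$ and cutting off, we can arrange that $v=x^{-2}k$ near $\scri$, with $k$ tangential and conormal of order $\alpha$.

Let $\mathsf d=x\partial_x$, and let $\mathcal Q$ stand for any differential operator built from b-derivatives with smooth coefficients. The Gauss and Riccati equations for the level sets of $x$ give
\[ -2x^2E'(v)_{ij}=\mathsf d(\mathsf d-3)k_{ij}-(\mathsf d\tr k)\,(\gamma_0)_{ij}+x^2\mathcal Qk,\qquad
-2x^2E'(v)_{xx}=\mathsf d(\mathsf d-2)\tr k+x^2\mathcal Qk . \]
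Subtracting the second equation from the trace of the first shows that $\mathsf d\tr k\in x^2\mathcal Qk+x^6C^\infty$. Hence
\[ \mathsf d(\mathsf d-3)k\in x^2\mathcal Qk+x^6C^\infty . \]
One integration shows that $k$ is conormal of order $\alpha+2$. A second one gives $k=x^3k_3$ up to a conormal remainder of order $\alpha+4$. There are no further indicial roots, so that iteration yields a full Taylor expansion with conormal remainders. Therefore $k\in x^3C^\infty$.
\end{proof}

\section{Growing Solutions of the Teukolsky Equation}\label{secteuk}
\subsection{Separation and the Teukolsky-Starobinsky Identities}
We use the Boyer-Lindquist coordinates and the Kinnersley frame $\ell,n,\mu,\bar\mu$, in which $\ell=((r^2+a^2)\partial_t+a\Xi\partial_\varphi)/\Delta+\partial_r$. We set
\[ K(r)=(r^2+a^2)\,\omega-a\Xi m,\qquad \hat K(p)=K(ip),\qquad \D=\partial_r-\frac{iK}\Delta,\qquad \D^\dagger=\partial_r+\frac{iK}\Delta . \]
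For $\Phi=e^{-i\omega t+im\varphi}R(r)S(p)$, the Teukolsky equation of spin $-2$ separates into (see \cite{DS,GH})
\begin{gather}
\Delta\D^\dagger\D R-\Delta'\D R+\big(\tfrac12\Delta''-3iK'-\lambda\big)R=0 , \label{radial}\\
-(\Theta S')'+\Big(\frac{(\hat K-\Theta')^2}{\Theta}+4\hat K'-\frac32\,\Theta''\Big)S=\lambda S . \label{angular}
\end{gather}
We require that $e^{im\varphi}S$ be a smooth spin-weighted function. We call $R$ {\em ingoing} if it is $\Delta^2e^{-i\int K/\Delta}$ times a function which is analytic and non-zero at $r_+$. Then $\Phi$ is smooth across the future horizon in a regular frame.

We need the classical identities of \cite{TP} in the following form (compare \cite{DS,GH}). We set $k_0=K(0)$ and $\lambda_\pm=\lambda\pm(1+a^2)$, and we assign the weights $1,1,2$ to $\omega,k_0,\lambda$.

\begin{Lemma}\label{lemmaTS}
If $R$ solves \eqref{radial}, then $T=\Delta^2\D^4R$ solves \eqref{radial} with $K$ replaced by $-K$. Moreover, $\Delta^2(\D^\dagger)^4T=\mathcal C^2R$, where $\mathcal C^2=D_0+144M^2\omega^2$ and
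\[ D_0=\lambda_-^2\lambda_+^2-8\omega k_0\lambda_-(2\lambda_-+3\lambda_+)+96\lambda_-(a^2\omega^2+k_0^2)-24a^2\lambda_-\lambda_++144(\omega k_0-a^2)^2 . \]
Finally,
\begin{equation}\label{TAB}
\Delta T=AR+2i\beta\,\D R ,
\end{equation}
where $A$ is a polynomial equal to $\lambda(\lambda\Delta-4K^2)$ up to terms of weight at most three, and
\[ \beta=K\big(\Delta'^2+4K^2\big)-\Delta\big(\Delta'K'+K\Delta''+2\lambda K\big)+2K''\Delta^2 . \]
\end{Lemma}
\begin{proof}
On $y=e^{-i\int K/\Delta}R$, the operator $\D$ acts as $\partial_r$, and
\[ \Delta y''+(2iK-\Delta')\,y'+\big(\tfrac12\Delta''-3iK'-\lambda\big)y=0 . \]
Eliminating $y''$ and $y'''$ from this equation and its first two derivatives gives \eqref{TAB}. After four differentiations only $y^{(4)}$ and its derivatives remain, and the result is the equation for $T$. In particular, the differential operator above maps cubic polynomials to cubic polynomials. Let $\mathcal C^2$ be the determinant of this map. Computing it in the Taylor basis at $r=0$ gives the stated formula, which is even in $K$.

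Evaluating the equation and its first three derivatives at $r_+$ shows that $\Delta^2(\D^\dagger)^4T=\mathcal C^2R$ if $y$ is the regular Frobenius solution. Exchanging $K$ and $-K$ gives the same identity for the other Frobenius solution. This proves the identity for generic parameters, and hence for all.
\end{proof}

As $r\to\infty$, the terms of order $r^8$ and $r^7$ in $\beta$ vanish, and
\begin{equation}\label{beta}
r^{-6}\beta\to\beta_\infty=4\omega^3-2\omega\lambda_++4k_0,\qquad\text{whereas}\qquad \beta(r_+)=K\,(\Delta'^2+4K^2)\big|_{r_+}.
\end{equation}

\begin{Lemma}\label{lemmaflux}
Let $\omega$ and $\lambda$ be real with $K(r_+)<0$, and let $R$ be ingoing. Then $|T|^2-\mathcal C^2|R|^2=H\beta$ with a constant $H<0$.
\end{Lemma}
\begin{proof}
The functions $\bar R$ and $T$ solve the same equation. By \eqref{TAB} and its counterpart for $-K$,
\[ \Delta\bar T=\bar A\bar R-2i\beta\,\D^\dagger\bar R,\qquad \Delta\,\mathcal C^2R=\bar AT-2i\beta\,\D^\dagger T . \]
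Therefore $|T|^2-\mathcal C^2|R|^2=-2i\beta\,(T\bar R'-T'\bar R)/\Delta$, and the Wronskian $(T\bar R'-T'\bar R)/\Delta$ is constant. As $r\to r_+$ we have $R\to0$, whereas $|T|$ tends to a positive multiple of $|(2\Delta'-2iK)(\Delta'-2iK)\,K\,(\Delta'+2iK)|\neq0$. Since $\beta(r_+)<0$, it follows that $H<0$.
\end{proof}

The substitution $r=-ip$, $M=0$, $R=\Theta S$ turns \eqref{radial} into \eqref{angular}. Consider the operator
\[ \mathsf L=\Theta\,\big(\partial_p-\hat K/\Theta\big)^4\,\Theta , \]
which maps smooth functions of spin weight $-2$ to smooth functions of spin weight $2$. By Lemma~\ref{lemmaTS}, the map $S\mapsto(\mathsf LS)(-p)$ preserves the eigenspaces of \eqref{angular}, and its square is $D_0$. Thus for a simple eigenvalue,
\begin{equation}\label{Ddef}
(\mathsf LS)(-p)=D\,S(p)\qquad\text{with}\qquad D^2=D_0 ,
\end{equation}
and $D$ is real if $\omega$ is real.

\subsection{Large Azimuthal Numbers}
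We now let $m\to\infty$ and set
\[ \omega=(1-a)\,m+\varpi,\qquad |\varpi-1|\leq\delta , \]
where $\delta>0$ is small and fixed. By Lemma~\ref{lemmaang} in the appendix, \eqref{angular} has a simple eigenvalue $\lambda$ which is holomorphic in $\varpi$, is real for real $\varpi$, and satisfies
\begin{equation}\label{lamasy}
\omega^2-\lambda=\Xi\,m\,(2\varpi-1)+o(m).
\end{equation}
Moreover, $K=(1-a)\,m\,(r^2-a)+\varpi\,(r^2+a^2)$. Hence \eqref{HR} implies that $K(r_+)<0$ for real $\varpi$ and large $m$.

We introduce $u\in(-\infty,0)$ by $du=r^2dr/\Delta$, so that $u=-x+O(x^3)$ near infinity. The function $\phi=rR/\Delta$ satisfies $\partial_u^2\phi=V\phi$ with
\[ V=\frac{\lambda\Delta-K^2}{r^4}+\frac{2i\,(2K'\Delta-K\Delta')}{r^4}+\frac{2\Delta'^2-3\Delta\Delta''}{2r^4}+\frac{\Delta\Delta'}{r^5}-\frac{2\Delta^2}{r^6}. \]
All positive powers of $r$ cancel, so that $V$ is a polynomial in $x$. In particular, $x^3R$ and $x^3T$ are smooth at $x=0$. Using \eqref{lamasy} and the identity $\Delta-(r^2-a)^2=(1+a)^2r^2-2Mr$, we find
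\begin{equation}\label{Vform}
V=m^2V_0+mV_1,\qquad V_0=\Xi^2x^2-2M(1-a)^2x^3 ,
\end{equation}
where $V_1$ is a polynomial in $x$ with uniformly bounded coefficients and $V_1|_{x=0}\to-\Xi\,(2\varpi-1)$. The function $V_0$ is negative at $r_+$. It has a single simple zero $u_0$ in $(-\infty,0)$ and is positive on $(u_0,0)$.

\begin{Lemma}\label{lemmalimit}
Let $R$ be ingoing, and let $v$ be the solution of $v''=(y^2-2\varpi+1)\,v$ which decays as $y\to+\infty$. Then, uniformly in $\varpi$,
\[ \lim_{m\to\infty}\ \frac1{\sqrt{\Xi m}}\:\frac{\partial_x\phi}{\phi}\bigg|_{x=0}=G(\varpi):=\frac{v'(0)}{v(0)} . \]
\end{Lemma}
\begin{proof}
For $\varpi=1$ we have $v=e^{-y^2/2}$, so that $v(0)\neq0$ if $\delta$ is small. It suffices to prove the claim along a subsequence of any sequence with $m\to\infty$ and $\varpi$ convergent.

{\em The region $u\leq u_0-Lm^{-2/3}$.} With $d=\min(1,u_0-u)$, the potential has size $m^2d$ and lies close to the negative real axis. We choose the root $\sqrt V$ which tends to $(\Delta'-iK)(r_+)/r_+^2$ as $u\to-\infty$. By \eqref{Vform}, $\re\sqrt V=O(d^{-1/2})$. As $u\to-\infty$, this real part converges, uniformly in $m$, to a limit which is positive if $\delta$ is small. Hence the integral of $\re\sqrt V$ over any subinterval is bounded below by a fixed constant. The Volterra equation for the error of the WKB solution $V^{-1/4}e^{\int\sqrt V}$ (see \cite[Chapter~6]{Ol}) therefore has a kernel bounded by
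\[ C\big(|\partial_u^2V|\,|V|^{-3/2}+|\partial_uV|^2|V|^{-5/2}\big), \]
and the integral of this bound is $O(L^{-3/2})$. The resulting solution decays as $u\to-\infty$, so it is the ingoing one. We conclude that $\partial_u\phi/\phi=\sqrt V\,(1+O(L^{-3/2}))$ at $u=u_0-Lm^{-2/3}$. We fix $L$ so large that the relative error is below $1/2$.

{\em The turning point.} After normalization, a subsequence of $\phi(u_0+m^{-2/3}y)$ converges in $C^1_{\rm loc}$ to a solution of $f''=\partial_uV_0(u_0)\,y\,f$, where $\partial_uV_0(u_0)>0$. By the first step, $f'/f$ is not real at $y=-L$. Thus $f$ is not a multiple of the real solution which decays as $y\to+\infty$, and so $\re(\bar ff')>0$ at some $y=L'>0$.

{\em The barrier.} For a large fixed $L''$ and large $m$, we have $\re V>0$ between $u_0+L'm^{-2/3}$ and the point where $x=L''(\Xi m)^{-1/2}$. Since $\partial_u\re(\bar\phi\,\partial_u\phi)=|\partial_u\phi|^2+\re V\,|\phi|^2$, the inequality $\re(\bar\phi\,\partial_u\phi)>0$ holds on this whole interval.

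{\em The boundary.} In the variable $y=\sqrt{\Xi m}\,x$, a normalized subsequence of $\phi$ converges to a non-zero solution of the equation for $v$. By the previous step, its modulus is non-increasing for $y\geq L''$. Hence it is a multiple of $v$.
\end{proof}

Since $D_0=\lambda^4+O(m^6)$, we can choose $\epsilon=\pm1$ such that
\begin{equation}\label{cdef}
c_m:=\epsilon D+12iM\omega=\omega^4+O(m^3).
\end{equation}
For real $\varpi$ we have $|c_m|^2=\mathcal C^2$.

\begin{Prp}\label{prpmode}
For every sufficiently large $m$ there is $\omega=(1-a)m+1+o(1)$ with $\im\omega>0$ for which the ingoing solution satisfies
\begin{equation}\label{robin}
x^3\,(T-c_mR)\big|_{x=0}=0 .
\end{equation}
\end{Prp}
\begin{proof}
By \eqref{TAB}, $T=(A/\Delta+2\beta K/\Delta^2)R+2i\beta R'/\Delta$. We insert $R=\Delta\phi/r$ and express $x^3T$ in terms of $\phi$ and $\partial_x\phi$. The coefficient of $\partial_x\phi$ tends to $-2i\beta_\infty$ as $x\to0$. The coefficient of $\phi$ is regular at $x=0$, because $x^3T$ is. Its value there is a polynomial in $\omega,k_0,\lambda$ whose part of highest weight is $\lambda^2-8\lambda\omega^2+8\omega^4$. By \eqref{lamasy}, this value is $\omega^4+O(m^3)$, and $\beta_\infty=2\omega^3+O(m^2)$. Since $\partial_x\phi/\phi=O(\sqrt m)$ at $x=0$, we obtain
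\[ \frac{T}{c_mR}\bigg|_{x=0}=1-\frac{4i}{(1-a)m}\:\frac{\partial_x\phi}{\phi}\bigg|_{x=0}+O(m^{-1}). \]
Therefore the holomorphic functions
\[ G_m(\varpi)=\frac{i\,(1-a)\,m}{4\sqrt{\Xi m}}\:\log\frac{T}{c_mR}\bigg|_{x=0} \]
converge uniformly to $G$. We have $G(1)=0$, and Green's formula gives $G'(1)=2\int_0^\infty v^2/v(0)^2>0$. By Hurwitz's theorem, $G_m$ has a zero $\varpi_m\to1$. This is \eqref{robin}.

For real $\varpi$, Lemma~\ref{lemmaflux} and $\beta_\infty>0$ give $|T/(c_mR)|<1$ at $x=0$. Thus $\im G_m<0$ on the real axis. Integrating $G_m'$ from $\re\varpi_m$ to $\varpi_m$ yields
\[ 0=\im G_m(\re\varpi_m)+\big(G'(1)+o(1)\big)\,\im\varpi_m , \]
and hence $\im\varpi_m>0$.
\end{proof}

\section{Reconstruction of the Metric}\label{secmetric}
For a complex solution $h$ of $E'(h)=0$, let $\dot\psi_0,\dot\psi_4$ be the linearized extreme components of the self-dual Weyl tensor, and $\dot{\bar\psi}_0,\dot{\bar\psi}_4$ those of the anti-self-dual part. They are independent of the gauge and of the variation of the frame. We use the Hertz potential construction of \cite{KC,Wa}, which holds in the presence of a cosmological constant \cite{DS,AB,BGL}.

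\begin{Prp}[Hertz potential]\label{prphertz}
Let $\Phi$ solve the Teukolsky equation of spin $-2$, and let $h[\Phi]$ be the associated complex tensor in the ingoing radiation gauge. Then $E'(h[\Phi])=0$. With $\zeta=r-ip$ and a suitable overall normalization,
\[ \dot\psi_0=0,\qquad \dot{\bar\psi}_0=\tfrac12\,\D^4\Phi,\qquad \zeta^4\dot\psi_4=-\tfrac32M\,\partial_t\Phi,\qquad \bar\zeta^4\dot{\bar\psi}_4=\tfrac18\,\mathsf L\Phi . \]
\end{Prp}
\noindent
The sign of the term involving $M$ plays no role in our argument.

The map $\Phi\mapsto h[\Phi]$ is a frame-covariant differential operator, so that $h[\Phi]$ is smooth across the horizon if $R$ is ingoing. It has the form
\[ h[\Phi]=h_0\;\ell\otimes\ell+h_1\,(\ell\otimes\mu+\mu\otimes\ell)+h_2\;\mu\otimes\mu . \]
Here $h_0$ and $h_1$ are obtained by applying to $\Phi$ two first order operators, each of which is $x$ times a combination of b-derivatives, and $h_2$ is a constant multiple of $(\ell+\zeta^{-1})(\ell-3\zeta^{-1})\Phi$. Since $x^3\Phi$ is smooth and $\ell-3\zeta^{-1}$ annihilates the leading term of $\Phi$, the functions $xh_0$, $xh_1$ and $h_2$ are smooth at $\scri$. As one-forms, $\ell$ and $x\mu$ are smooth, and $\mu$ has no $dx$-component. Hence $x^2h[\Phi]$ is smooth up to $\scri$, and its $xx$-component vanishes there.

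\begin{Thm}\label{thmlinear}
For every sufficiently large $m$, the equation $E'(h)=0$ has a solution $h\in x^3C^\infty$ which is a mode of type $(z,m)$ with $\re z>0$, and for which neither $\dot{\bar\psi}_0$ nor $\dot\psi_4$ vanishes identically.
\end{Thm}
\begin{proof}
We take $\Phi$ from Proposition~\ref{prpmode} and set $z=-i\omega$. The reflection $\Pi:p\mapsto-p$ is an isometry which fixes $\ell$ and $n$ and maps $\mu$ to $-\bar\mu$. Hence it exchanges $\dot\psi_j$ and $\dot{\bar\psi}_j$ for $j=0,4$. By \eqref{Ddef} and \eqref{cdef}, the solution $h=h[\Phi]+\epsilon\,\Pi^*h[\Phi]$ has
\begin{equation}\label{psih}
\dot{\bar\psi}_0=\frac{T\,S}{2\Delta^2}\,e^{-i\omega t+im\varphi},\qquad \dot\psi_4=\frac{c_m\,R\,S}{8\,\zeta^4}\,e^{-i\omega t+im\varphi},
\end{equation}
and these functions are not identically zero.

We rescale $\ell$ by $\sqrt{\Delta/2U}$ and $n$ by the inverse factor. This multiplies $\dot{\bar\psi}_0$ by $\Delta/2U$ and $\dot\psi_4$ by $2U/\Delta$. On $\scri$, the conformally rescaled frame has $e_3$ normal to $\scri$ and $e_0=\partial_t$. Thus \eqref{robin} and its image under $\Pi$ say precisely that the linearization of \eqref{bc} holds. Consequently, the linearized Cotton-York tensor of the boundary metric has the form
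\[ \dot{\mathcal B}=f\,\big(\tfrac32\,e_0\otimes e_0+\tfrac12\gamma_0\big)+e_0\otimes q+q\otimes e_0,\qquad q\perp e_0 . \]
It is divergence-free, because $\gamma_0$ is conformally flat. Since $e_0$ is a unit Killing field, this means that
\[ e_0f+\mathrm{div}\,q=0,\qquad \big(\nabla_{e_0}q+\nabla_qe_0+\tfrac12\nabla f\big)^\perp=0 . \]
These equations imply that the current $(\frac12|f|^2+|q|^2)\,e_0+\re(\bar fq)$ is conserved. It is timelike wherever $\dot{\mathcal B}\neq0$, and its flux through $\{t=\mathrm{const}\}$ is proportional to $e^{2t\re z}$. Therefore $\dot{\mathcal B}=0$.

Since $\scri$ is simply connected, the perturbation of the boundary metric is of the form $\Lie_Y\gamma_0-2f_0\gamma_0$ (see \cite{GG}). The field $(\Lie_{\partial_t}-z)Y$ is a conformal Killing field. On the conformal Killing fields of the Einstein cylinder, $\Lie_{\partial_t}$ has imaginary eigenvalues. After subtracting such a field and projecting in $\varphi$, we may thus assume that $Y$ and $f_0$ are modes of type $(z,m)$. We extend $xf_0\partial_x+Y$ to a mode $X$, choosing $\partial_xY$ on $\scri$ according to \eqref{gaugebd} so that $h-\Lie_Xg\in xC^\infty$. Now Lemma~\ref{lemmaFG} applies, and its proof preserves modes. These gauge transformations leave \eqref{psih} unchanged.
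\end{proof}

\section{Resolvent Estimates}\label{secres}
In this section $m\in\Z$ is arbitrary but fixed, and $L$ stands for $L_1$ or $L_2$. We let $L(z)=e^{-z\tau}Le^{z\tau}$ act on stationary tensors with azimuthal number $m$, and we use the same notation for other stationary operators. Let $H^k$ be the space of such tensors whose b-derivatives up to order $k$ lie in $L^2(\Sigma,x^{-4}dx\,d\mu_{S^2})$, with norm $\|\cdot\|_k$. We set $\Hi=\bigcap_kH^k$. The elements of $\Hi$ are conormal of order $3/2$. The space $C_0^\infty$ of smooth tensors vanishing near $\scri$ is dense in $H^k$ and in $\Hi$.

We begin with a red-shift estimate in the spirit of \cite{DR,Va,War}.

\begin{Lemma}\label{lemmared}
There is $k_*$ such that for every $k\geq k_*$ and every compact subset of $\{\re z>0\}$ there are $\eta,C>0$ with
\[ \|v\|_{k+1}\leq C\big(\|L(z)v\|_k+\|v\|_k\big) \]
for all $z$ in this subset and all smooth $v$ supported in $r\leq r_++\eta$.
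\end{Lemma}
\begin{proof}
On tensors with azimuthal number $m$, the derivative $\nabla_\varphi$ acts algebraically. Hence by \eqref{ghor}, near the horizon
\[ UL(z)=-\Delta\,\partial_r^2+\ns^*\ns-(2bz-\mathcal A)\,\partial_r+\cdots,\qquad b=r^2+a^2-\Delta>0 . \]
Here $\ns$ is an $r$-independent connection on $(S^2,\slashed g)$, the matrix $\mathcal A$ is independent of $z$, and the dots stand for angular operators of order at most one. For $0\leq j\leq k$, the tensor $w=\ns^{k-j}\partial_r^jv$ satisfies
\[ -\Delta w''+\ns^*\ns w-(j\Delta'+2bz-\mathcal A)\,w'=f_j,\qquad |f_j|\leq C\big(|L(z)v|_k+|v|_k+|\ns v|_k\big), \]
where $|\cdot|_k$ is the pointwise norm of all derivatives up to order $k$. We multiply by $-e^{Nr}\bar w'$, take the real part and integrate by parts. The boundary terms at $r_0$ have a favorable sign because $\Delta(r_0)<0$. Thus
\[ \int e^{Nr}\Big\{\Big(\big(j-\tfrac12\big)\Delta'-\tfrac12N\Delta-|\mathcal A|\Big)|w'|^2+\tfrac12N\,|\ns w|^2\Big\}\leq\int e^{Nr}\,|f_j|\,|w'| . \]
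We choose $k_*$ such that $(k_*-\frac12)\Delta'-|\mathcal A|\geq2$ near the horizon. Given $N$, we choose $\eta$ such that $N\Delta\leq2$ for $r\leq r_++\eta$. For $j=k$, the coefficient of $|w'|^2$ is then at least one. For $j<k$ we have $|w'|\leq C(|\ns v|_k+|v|_k)$. We sum over $j$ and take $N$ so large that all terms $|\ns v|_k^2$ are absorbed on the left.
\end{proof}

Near infinity we compare with hyperbolic space, where the relevant positivity is well known \cite{GL}. For $s\geq0$, let $\|\cdot\|_{k,s}$ be the norm of $H^k$ in which multiplication by $xs$ also counts as a derivative.

\begin{Lemma}\label{lemmainf}
Given $k$ and $c$, there are $x_0,C>0$ with the following property. If $s\geq0$ and $|z-s|\leq c$, then $L(z)$ coincides on $\{x<x_0\}$ with an invertible operator $\tilde L$ on the static slice of AdS space, and
\[ \sum_{j=0}^2\big\|(x\partial,xs)^jv\big\|_{k,s}\leq C\,\|\tilde Lv\|_{k,s}. \]
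\end{Lemma}
\begin{proof}
Let $L_0(s)$ be the corresponding operator on AdS space, acting on tensors proportional to $e^{st}$ in static coordinates. If we multiply each time index by $i$, then $L_0(s)$ becomes the Riemannian version of $L$ on hyperbolic four-space, acting on tensors with the real frequency $s$ in Euclidean time. This operator is $\nabla^*\nabla+3$ on one-forms, $\nabla^*\nabla+6$ on pure trace tensors, and $\nabla^*\nabla-2$ on trace-free tensors. On the latter, the Weitzenb\"ock formula gives $\nabla^*\nabla\geq4$. Hence $L_0(s)$ is self-adjoint with $L_0(s)\geq2$.

Interior elliptic estimates on the unit balls of hyperbolic space now bound two more of the derivatives $(x\partial,xs)$ than are controlled for $L_0(s)v$, uniformly in $s$. Since $L_0(s)$ commutes with rotations, the stated estimate follows for $L_0(s)$.

On tensors with azimuthal number $m$, the static Killing field acts as $z-iam$. Since $g-g_0\in x^3C^\infty$, the difference $L(z)-L_0(s)$ is $x$ times a second order expression in $(x\partial,xs)$ with bounded smooth coefficients. For a cutoff $\chi$ and small $x_0$, the operator $\tilde L=L_0(s)+\chi(x/x_0)\,(L(z)-L_0(s))$ is therefore inverted by a Neumann series.
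\end{proof}

\begin{Prp}\label{prpmero}
The operator $L(z):\Hi\to\Hi$ has an inverse which is meromorphic in $\{\re z>0\}$, with principal parts of finite rank.
\end{Prp}
\begin{proof}
Let $k\geq k_*$, and let $\mathscr D^k$ be the completion of $C_0^\infty$ in the norm $\|v\|_k+\|x\partial v\|_k+\|L(0)v\|_k$. Then $L(z):\mathscr D^k\to H^k$ is a holomorphic family of bounded operators.

For $r>r_+$, every non-zero covector which annihilates $\partial_\tau$ and $\partial_\varphi$ is spacelike. We may add to $L(z)$ a large multiple of $-(\Lie_{\partial_\varphi}-im)^2$ without changing its action. Thus $L(z)$ is elliptic on compact subsets of $\{r>r_+\}$. Patching the elliptic estimate with Lemmas~\ref{lemmared} and~\ref{lemmainf} gives
\[ \|v\|_{\mathscr D^k}\leq C\big(\|L(z)v\|_k+\|v\|_{H^k(\{x\geq x_1\})}\big) \]
for some $x_1>0$. The last norm is compact relative to $\mathscr D^k$. Hence $L(z)$ is semi-Fredholm, and its index is constant in the half plane.

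Next, $L(s)$ is invertible for large real $s$. To see this, we take $x_0$ from Lemma~\ref{lemmainf}, and we cap off $\{x\geq x_0/4\}$ to obtain a stationary axisymmetric Lorentzian metric with compact spacelike slices, whose only boundary is $r=r_0$. On this space-time, the energy estimate for wave equations and the Laplace transform give, for large $s$, an inverse of $L(s)$ with
\[ s\,\|v\|_{k+1,s}\leq C\,\|L(s)v\|_{k,s}. \]
We glue this inverse to $\tilde L^{-1}$ with cutoffs whose derivatives are supported in $x_0/4<x<x_0$. The commutators with the cutoffs have first order. By the two estimates, they produce errors of norm $O(1/s)$, so that $L(s)$ is surjective. Applying the two estimates to the cut-off parts of an element of the kernel shows in the same way that $L(s)$ is injective.

The analytic Fredholm theorem now gives a meromorphic inverse $H^k\to\mathscr D^k$. The inverses for different $k$ agree for large real $z$, and hence everywhere. Their poles have the same orders because $C_0^\infty$ is dense. The claim follows.
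\end{proof}

\section{Approximate Solutions of the Einstein Equations}\label{secapprox}
The operator $L_1(z)^{-1}$ may have poles, so that a solution of the gauge-fixed equation need not satisfy the gauge condition. The next lemma removes this obstruction.

\begin{Lemma}\label{lemmaonto}
For $\re z>0$, the operator $\B(z)$ maps the symmetric tensors in $\Hi$ onto the one-forms in $\Hi$.
\end{Lemma}
\begin{proof}
By \eqref{ident}, the range of $\B(z)$ contains the range of $L_1(z)$. The latter contains all $f$ for which $L_1(\cdot)^{-1}f$ is regular at $z$, and these form a closed subspace of finite codimension. Hence the range of $\B(z)$ is closed.

Consider a continuous functional which annihilates it. We extend the metric slightly beyond $r_0$. Composed with restriction to $\Sigma$ and projection onto the azimuthal number $m$, the functional defines a distribution $Y$ which vanishes for $r<r_0$. The transpose of $\B$ is a multiple of the trace-reversed Killing operator, so that $e^{-z\tau}Y$ solves the Killing equation. A distributional Killing field is smooth, and it vanishes identically if it vanishes on an open set. Thus $Y=0$. By density of $C_0^\infty$, the functional is zero.
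\end{proof}

\begin{Prp}\label{prpsolve}
Let $F\in x^6C^\infty$ be a generalized mode of type $(z_0,m)$ with $\re z_0>0$ and $\B F=0$. Then there is a generalized mode $v\in x^3C^\infty$ of the same type with $E'(v)=F$.
\end{Prp}
\begin{proof}
We write $F=\Res_{z_0}e^{z\tau}\hat F(z)$, where $\hat F(z)$ is a polynomial in $(z-z_0)^{-1}$ with coefficients in $\Hi$. The condition $\B F=0$ says that $\B(z)\hat F(z)$ is holomorphic at $z_0$. Let $N$ be the order of the pole of $L_1(z)^{-1}$ at $z_0$. Applying Lemma~\ref{lemmaonto} to one Taylor coefficient after the other, we find a polynomial $P(z)$ with coefficients in $\Hi$ such that
\[ \B(z)\big(\hat F(z)-P(z)\big)=O\big((z-z_0)^N\big). \]
We set
\[ v=2\Res_{z_0}e^{z\tau}L_2(z)^{-1}\big(\hat F(z)-P(z)\big). \]
Then $L_2v=2F$. Moreover, $\B(z)L_2(z)^{-1}=L_1(z)^{-1}\B(z)$ implies that $\B v=0$. By \eqref{ident}, $E'(v)=F$. Since $v$ is conormal of order $3/2$, Lemma~\ref{lemmaFG} completes the proof.
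\end{proof}

From now on, $h$ is a mode of type $(z,m)$ given by Theorem~\ref{thmlinear}, and $\nu=\re z$. We call a quantity {\em negligible} if it is smooth up to $\scri$ and each of its derivatives is $O(e^{N\tau})$ as $\tau\to-\infty$ for every $N$, uniformly on $\Sigma$. By Taylor's formula, if $f$ is smooth up to $\scri$ and $x^kf$ is negligible, then $f$ is negligible.

\begin{Prp}\label{prpformal}
For sufficiently negative $\tau$ there is a Lorentzian metric $g_*$ such that $E(g_*)$ is negligible, $g_*-g\in x^3C^\infty$, and all derivatives of the components of $x^{-3}(g_*-g-\re h)$ are $O(e^{3\nu\tau/2})$.
\end{Prp}
\begin{proof}
We construct real tensors $h_1=\re h$, $h_2,h_3,\ldots\in x^3C^\infty$, where $h_j$ is a sum of generalized modes of the types
\[ \big(\kappa z+\kappa'\bar z,\ (\kappa-\kappa')\,m\big)\qquad\text{with integers }\kappa,\kappa'\geq0,\quad\kappa+\kappa'=j . \]
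The requirement is that $g_N=g+h_1+\cdots+h_N$ satisfies $E(g_N)=O(e^{(N+1/2)\nu\tau})$ with all derivatives. This holds for $N=1$.

Suppose that it holds for $N$. The frame derivatives preserve $x^3C^\infty$, so that the nonlinear terms in $E$ lie in $x^6C^\infty$. Taylor expansion gives
\[ E(g_N)=F+O(e^{(N+3/2)\nu\tau}), \]
where $F\in x^6C^\infty$ is a real sum of generalized modes of the above types with $j=N+1$. The contracted Bianchi identity for $g_N$ implies that $\B F=O(e^{(N+3/2)\nu\tau})$. This forces $\B$ to annihilate each summand of $F$. We apply Proposition~\ref{prpsolve} to each summand and take the real part to obtain $h_{N+1}$ with $E'(h_{N+1})=-F$.

Finally we set $g_*=g+\sum_j\chi(\tau+T_j)\,h_j$, where $\chi(\tau)=1$ for $\tau\leq-1$ and $\chi(\tau)=0$ for $\tau\geq0$. If $T_j\to\infty$ fast enough, then for each $N$ all derivatives of $x^{-3}(g_*-g_N)$ are $O(e^{(N+1/2)\nu\tau})$, as in Borel's lemma.
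\end{proof}

\section{The Conformal Field Equations}\label{secconf}
\subsection{The Equations}
We write Friedrich's equations \cite{Fr} in terms of the tractor connection of \cite{BEG}. Let $\mathbb V$ be a vector bundle with a fibre metric of signature $(4,2)$ and a frame $X,Z_0,\ldots,Z_3,Y$ whose only non-zero products are $\langle X,Y\rangle=1$ and $\langle Z_i,Z_j\rangle=\eta_{ij}$. The sections $Z_1,Z_2$ span a copy of $TS^2$ and exist only locally. All our formulas are covariant under their rotations. A metric connection $\mathsf D$ on $\mathbb V$ has the form
\[ \mathsf DX=\theta^iZ_i+bX,\qquad \mathsf DZ_i=\omega^j{}_iZ_j-\theta_iY-P_iX,\qquad \mathsf DY=P^iZ_i-bY \]
with one-forms $\theta^i,b,\omega^j{}_i,P_i$. We assume that the $\theta^i$ form a coframe, with dual frame $e_i$, and we denote the curvature of $\mathsf D$ by $\mathcal F$. We also assume that there is a section
\[ \I=\sigma Y+n^iZ_i+\rho X\qquad\text{with}\qquad\langle\I,\I\rangle=1,\quad\mathsf D\I=0 . \]
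In particular,
\begin{equation}\label{dsigma}
d\sigma=\sigma b+n_i\theta^i .
\end{equation}
For a tensor $w_{ijkl}$ with the symmetries of a Weyl tensor we set
\[ w^{ij}=\tfrac12w^{ij}{}_{kl}\,\theta^k\wedge\theta^l,\qquad \Psi=\tfrac12w^{ij}\,X\wedge Z_i\wedge Z_j,\qquad \F(w)=\iota_\I\Psi . \]
We regard $\F(w)$ as a two-form with values in the skew endomorphisms of $\mathbb V$. Explicitly, $\F(w)X=0$ and $\F(w)Z_i=w^j{}_i\,(\sigma Z_j-n_jX)$. Note that $\F(w)\I=0$. Let $\nabla w=dw+\omega\cdot w+3b\otimes w$. The field equations state that the quantities
\begin{equation}\label{zero}
\mathcal Z=\mathcal F-\F(w)\qquad\text{and}\qquad\Lambda_{jkl}=\nabla^iw_{ijkl}
\end{equation}
vanish.

\begin{Lemma}\label{lemmaident}
\begin{itemize}
\item[(a)] If $\mathcal Z=0$, then $\tilde g=\sigma^{-2}\eta_{ij}\theta^i\theta^j$ satisfies $\Ric(\tilde g)=-3\tilde g$ where $\sigma>0$.
\item[(b)] In general, $\mathsf D\mathcal Z$ and $\nabla^j\Lambda_{jkl}$ are linear combinations of the components of $\mathcal Z$ and $\Lambda$. The coefficients are smooth functions of the unknowns and their first derivatives, also at $\sigma=0$.
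\end{itemize}
\end{Lemma}
\begin{proof}
(a) We pass to the frame with $X'=X/\sigma$ and $Z_i'=Z_i-n_iX/\sigma$. Then $\theta'=\theta/\sigma$ and $\I=Y'+\frac12X'$, and $\mathsf D\I=0$ gives $b'=0$ and $P'=-\frac12\theta'$. Since $\mathcal FX'=0$, the connection $\omega'$ is torsion-free. The equation $\mathcal FZ_i'=\sigma w^j{}_iZ_j'$ says that its curvature is $\sigma w^{ij}-\theta'^i\wedge\theta'^j$. The first term is trace-free.

(b) The symmetries of $w$ imply that $w^{ij}\wedge\theta_j=0$ and $w^{[ij}\wedge\theta^{k]}=0$. Hence $\mathsf D\Psi$ contains only terms $X\wedge Z_i\wedge Z_j$. We eliminate $d\theta^k$ by the torsion $\mathcal T^k$, which is the $Z_k$-component of $\mathcal FX=\mathcal ZX$. This gives
\[ \mathsf D\Psi=\tfrac14\,\nabla_qw^{ij}{}_{kl}\;\theta^q\wedge\theta^k\wedge\theta^l\;X\wedge Z_i\wedge Z_j+(\text{terms linear in }\mathcal T). \]
In four dimensions, the first term is the Hodge dual of $\Lambda$ in all its indices, up to a constant. Since $\mathsf D\mathcal F=0$ and $\mathsf D\I=0$, we have $\mathsf D\mathcal Z=\pm\iota_\I\mathsf D\Psi$. This proves the first claim.

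Next, $\F(w)\cdot\Psi=0$, because $X\wedge X=0$ and $w^i{}_k\wedge w^{kj}$ is symmetric in $i,j$. Thus $\mathsf D(\mathsf D\Psi)=\mathcal Z\cdot\Psi$. The left side consists of the dual of $\nabla^j\Lambda_{jkl}$, of terms linear in $\Lambda$ and $\mathcal T$, and of terms containing $d\mathcal T$. The latter are expressed by $\mathsf D\mathcal Z$ and $\mathcal Z$, so that the second claim follows from the first.
\end{proof}

\subsection{The Reference Configuration}
Let $\bar g_*=x^2g_*$. We choose an orthonormal frame of $\bar g_*$ such that $e_0$ is normal to the slices, $e_1,e_2$ are tangent to the spheres, and $e_3$ points towards increasing $x$. The tractor connection of $\bar g_*$ is given by its coframe, by $b=0$, by the Levi-Civita connection and by the Schouten tensor. We set
\[ w_*=x^{-1}\,\mathrm{Weyl}(\bar g_*),\qquad \I=xY+(\nabla^ix)Z_i-\tfrac14\big(\Box x+P^i{}_i\,x\big)X . \]
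Since $\bar g_*-\bar g=O(x^3)$, the tensor $w_*$ is smooth. On $\scri$, the difference from the Kerr-AdS value comes only from the second $x$-derivatives of the tangential components of the metric. It is thus invariant under $e_3\mapsto-e_3$, and so the magnetic part of $w_*$ vanishes on $\scri$.

The quantities $\mathsf D\I$, $\langle\I,\I\rangle-1$, $\mathcal Z$ and $\Lambda$ are smooth up to $\scri$. They are linear in $E(g_*)$ and its derivatives, with coefficients having at most poles at $x=0$ (see \cite{BEG,Fr}). Hence they are negligible. The first two vanish on $\scri$, again because $\bar g_*-\bar g=O(x^3)$.

We normalize $\I$ to have length one. Then we add to the connection the one-form $v\mapsto\langle\mathsf D\I,v\rangle\I-\langle\I,v\rangle\mathsf D\I$. The resulting connection $\mathsf D_*$ satisfies $\mathsf D_*\I=0$ exactly, and the quantities \eqref{zero} for $(\mathsf D_*,w_*)$ are still negligible. From now on $\I$ is fixed. Thus $\sigma/x-1$ is negligible, and on $\scri$ we have $\sigma/x=1$ and $n=(0,0,0,1)$.

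Along $\scri$, the connection $\mathsf D_*$ agrees with the tractor connection of $\bar g$. The pull-back of $\F(w)$ to $\scri$ is determined by $\F(w)Z_i=-w_{3i}X$, and hence by the magnetic part of $w$. In particular, the pull-back of $\mathsf D_*$ to $\scri$ is flat.

\subsection{Hyperbolic Reduction}
Let $\mathcal N$ be the future unit normal of the slices with respect to $\bar g$. It is tangent to $\scri$. We look for a solution of the form
\[ \mathsf D=\mathsf D_*+\alpha\qquad\text{with}\qquad\alpha\,\I=0\quad\text{and}\quad\alpha(\mathcal N)=0 , \]
where $\alpha$ is a small one-form with values in the skew endomorphisms. The first condition preserves $\mathsf D\I=0$, and the second is our gauge condition. We impose the equation $\iota_{\mathcal N}\mathcal Z=0$. It reads
\begin{equation}\label{transport}
\Lie^*_{\mathcal N}\,\alpha=\iota_{\mathcal N}\big(\F(w)-\mathcal F_*\big),
\end{equation}
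where $\Lie^*$ is the Lie derivative coupled to $\mathsf D_*$. This transport equation is compatible with both conditions on $\alpha$, and its right side contains no derivatives of the unknowns.

For $w$ we use Friedrich's boundary-adapted equations. From now on, $\ell,n=(e_0\pm e_3)/\sqrt2$ and $\mu=(e_1+ie_2)/\sqrt2$ are formed from the unknown frame and act as derivatives. In the Newman-Penrose formalism, $\Lambda$ has the eight complex components
\[ p_j=\ell\,w_{j+1}-\bar\mu\,w_j+\cdots,\qquad q_j=n\,w_j-\mu\,w_{j+1}+\cdots\qquad(j=0,\ldots,3), \]
where the dots stand for products of connection coefficients with components of $w$. We impose
\begin{equation}\label{bianchi}
q_0=0,\qquad p_{j-1}+q_j=0\quad(j=1,2,3),\qquad p_3=0 .
\end{equation}
At a covector $\xi$, the symbol of this system is the sum over $j=0,\ldots,3$ of the Hermitian forms with matrix
\[ \begin{pmatrix}\xi(n)&-\xi(\mu)\\-\xi(\bar\mu)&\xi(\ell)\end{pmatrix}\qquad\text{in the variables }(w_j,w_{j+1}). \]
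It is definite whenever $\xi$ is timelike. Thus \eqref{transport} and \eqref{bianchi} form a symmetric hyperbolic system, and all its characteristics leave the region through $r=r_0$.

By \eqref{dsigma}, on $\scri$ the vectors $e_0,e_1,e_2$ are tangential and $e_3(\sigma)=1$, for every value of $\alpha$. Hence the boundary matrix is independent of the unknowns. Its quadratic form is $(|w_4|^2-|w_0|^2)/\sqrt2$. Therefore \eqref{bc} is a maximal dissipative boundary condition. It is satisfied by $w_*$.

\begin{Prp}\label{prpexist}
For sufficiently negative $\tau$, the system \eqref{transport}, \eqref{bianchi} with the boundary condition \eqref{bc} has a smooth solution for which $\mathcal U=(\alpha,w-w_*)$ is negligible.
\end{Prp}
\begin{proof}
The system has the form $A^\mu(\cdot,\mathcal U)\,\partial_\mu\mathcal U=G(\cdot,\mathcal U)+f$, where $G(\cdot,0)=0$ and $f$ is negligible. For small $\mathcal U$, its coefficients have bounded derivatives and $A^\tau$ is positive, uniformly as $\tau\to-\infty$.

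We use the theory of quasilinear symmetric hyperbolic systems with a characteristic boundary of constant multiplicity and a linear maximal dissipative boundary condition, due to Gu\`es \cite{Gu} (see also \cite{Se}). Let $\tn\cdot\tn_k$ be the Sobolev norm on a compactified slice in which b-derivatives count once and $\partial_x$ counts twice. This theory provides $k_1$ and $\varepsilon>0$ with the following property. For a smooth source which vanishes in the past, there is a unique smooth solution which vanishes in the past. It can be continued as long as $\tn\mathcal U\tn_{k_1}\leq\varepsilon$, and on this interval it obeys tame energy estimates of every order $k\geq k_1$. By the uniformity of the coefficients and Gr\"onwall's lemma, these estimates take the form
\begin{equation}\label{energy}
\tn\mathcal U(\tau)\tn_k\leq C_k\,\sup_{\tau'\leq\tau}\,e^{C_k(\tau-\tau')}\,\|f(\tau')\|_{C^k},
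\end{equation}
with $C_k$ independent of the initial time.

We apply this result with $f$ replaced by $(1-\chi(\tau+T))f$, where $\chi$ is as in the proof of Proposition~\ref{prpformal}. The right side of \eqref{energy} is $O(e^{N\tau})$ for all $k$ and $N$, uniformly in $T$. In particular, it is smaller than $\varepsilon/2$ for $k=k_1$ and $\tau\leq\tau_1$, with $\tau_1$ independent of $T$. Hence all these solutions exist up to time $\tau_1$. The norms $\tn\cdot\tn_k$ together control all $C^k$-norms, so that a subsequence converges as $T\to\infty$ to a negligible solution.
\end{proof}

\subsection{Propagation of the Constraints}
\begin{Prp}\label{prpconstraint}
The solution of Proposition~\ref{prpexist} satisfies $\mathcal Z=0$ and $\Lambda=0$. Moreover, the pull-back of $\alpha$ to $\scri$ vanishes.
\end{Prp}
\begin{proof}
Since $\iota_{\mathcal N}\mathcal Z=0$, Cartan's formula gives $\Lie^*_{\mathcal N}\mathcal Z=\iota_{\mathcal N}\mathsf D\mathcal Z$. The self-dual part of $\nabla^j\Lambda_{jkl}$ has the principal terms
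\[ n\,p_j-\mu\,p_{j+1}-\ell\,q_{j+1}+\bar\mu\,q_j\qquad(j=0,1,2). \]
By \eqref{bianchi}, they are equal to
\[ (\ell+n)\,p_j-\mu\,p_{j+1}-\bar\mu\,p_{j-1}\qquad\text{with }p_{-1}=p_3=0 . \]
By Lemma~\ref{lemmaident}(b), the quantities $(\mathcal Z,p_0,p_1,p_2)$ thus satisfy a linear homogeneous system with bounded coefficients. It is symmetric hyperbolic, because the symbol for $(p_0,p_1,p_2)$ is a principal submatrix of the symbol of \eqref{bianchi}. Its boundary matrix vanishes on $\scri$, where $\mathcal N$, $\ell+n$ and $\mu$ are tangential, and its characteristics leave through $r=r_0$. Hence the $L^2$-norms satisfy
\[ \|(\mathcal Z,p)(\tau)\|\leq C\,e^{C(\tau-\tau')}\,\|(\mathcal Z,p)(\tau')\|\qquad\text{for }\tau'<\tau . \]
Since $\mathcal Z$ and $\Lambda$ are negligible, the right side tends to zero as $\tau'\to-\infty$. This proves the first claim.

We now pull back the identity $\mathsf D\mathcal F=0$ to $\scri$. As $\mathcal F=\F(w)$, it says that the divergence of the magnetic part $\mathcal B$ is a linear combination of the components of $\mathcal B$. By \eqref{bc}, the only remaining components are $f=\mathcal B_{00}$ and $q_A=\mathcal B_{0A}$ with $A=1,2$, and $\mathcal B_{AB}=\frac12f\delta_{AB}$. They satisfy a linear homogeneous system with the principal part
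\[ e_0f-e_1q_1-e_2q_2,\qquad e_0q_A-\tfrac12\,e_Af . \]
This system is symmetrizable hyperbolic, with characteristic speeds at most $1/\sqrt2$. Since the magnetic part of $w_*$ vanishes, $\mathcal B$ is negligible, and the same argument as above gives $\mathcal B=0$.

Consequently, the pull-back of the right side of \eqref{transport} to $\scri$ is zero. The pull-back of $\alpha$ is then a negligible solution of a homogeneous transport equation, and so it vanishes.
\end{proof}

\section{Proof of Instability}\label{secproof}
\begin{proof}[Proof of Theorem~\ref{thmmain}]
We set $\tilde g=\sigma^{-2}\eta_{ij}\theta^i\theta^j$, where $\theta^i$ is the coframe of the solution in Proposition~\ref{prpexist}. By Proposition~\ref{prpconstraint} and Lemma~\ref{lemmaident}(a), this metric solves the Einstein equations, and $x^2\tilde g$ induces $\gamma_0$ on $\scri$. The difference $x^2(\tilde g-g_*)$ is negligible. By Proposition~\ref{prpformal},
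\begin{equation}\label{expand}
x^2\tilde g=x^2(g+\re h)+O(e^{3\nu\tau/2})
\end{equation}
with all derivatives. This gives (i) and (ii) for sufficiently negative $\tau$.

In Newman-Penrose components,
\[ I=\psi_0\psi_4-4\psi_1\psi_3+3\psi_2^2,\qquad J=\psi_0\psi_2\psi_4+2\psi_1\psi_2\psi_3-\psi_2^3-\psi_0\psi_3^2-\psi_4\psi_1^2 . \]
Hence $\mathcal S=81\,\psi_2^4\,\psi_0\psi_4$, up to terms which are at least cubic in $\psi_0,\psi_1,\psi_3,\psi_4$. In Kerr-AdS these four components vanish, and $\psi_2=-M/\zeta^3\neq0$. On compact subsets of the exterior region, \eqref{expand} therefore gives
\[ \mathcal S(\tilde g)=81\,\psi_2^4\;\dot\psi_0[\re h]\;\dot\psi_4[\re h]+O(e^{5\nu\tau/2}), \]
where
\[ \dot\psi_j[\re h]=\tfrac12\Big(\dot\psi_j[h]+\overline{\dot{\bar\psi}_j[h]}\Big). \]
We choose the circle $\Gamma$ such that $R$, $T$ and $S$ are non-zero on it. By \eqref{psih}, each of the two factors $\dot\psi_j[\re h]$ is then $e^{\nu\tau}$ times a non-zero trigonometric polynomial in $m\varphi+\tau\im z$. So is their product, with $e^{2\nu\tau}$ in place of $e^{\nu\tau}$. It follows that
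\[ \max_\Gamma|\mathcal S(\tilde g)|=(c_0+o(1))\,e^{2\nu\tau}\qquad\text{with }c_0>0 . \]
This proves (iii) for sufficiently negative $\tau$. Since $g$ is stationary, a translation in $\tau$ completes the proof.
\end{proof}

\section{Concluding Remarks}
The construction works for every sufficiently large $m$. Thus each black hole satisfying \eqref{HR} is the past limit of infinitely many solutions, whose leading terms have different azimuthal numbers. In the static frame at infinity, their frequencies are $m+1+o(1)$.

The sign in Lemma~\ref{lemmaflux} is reversed if $\Omega<1$, and our theorem says nothing about such black holes. For them a different and much slower instability has been conjectured, caused by the logarithmic decay of linear waves \cite{HS}. This remains open, as does the borderline case $\Omega=1$. We also exclude extreme black holes, because Lemma~\ref{lemmared} needs a positive surface gravity.

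Finally, our solutions are controlled only until they have moved a fixed distance away from the Kerr-AdS family. What happens afterwards is so far known only from numerical simulations such as \cite{CL}.

\appendix
\section{The Lowest Angular Eigenvalue}
\begin{Lemma}\label{lemmaang}
There is $\delta>0$ such that for large $m$ and $\omega=(1-a)m+\varpi$ with $|\varpi-1|\leq\delta$, the equation \eqref{angular} has a simple eigenvalue $\lambda$ which is holomorphic in $\varpi$ and real for real $\varpi$. Uniformly in $\varpi$,
\[ \lambda=(1-a)^2m^2+m\,\big(\Xi-2a(1-a)\,\varpi\big)+o(m). \]
In particular, \eqref{lamasy} holds.
\end{Lemma}
\begin{proof}
Let $W$ be the potential in \eqref{angular}. We first take $\varpi$ real, so that the operator is self-adjoint on $L^2(-a,a)$. We have
\[ \hat K=-(1-a)\,m\,(p^2+a)+\varpi\,(a^2-p^2)\qquad\text{and}\qquad(p^2+a)^2=\Theta+(1+a)^2p^2 . \]
Hence $W-(1-a)^2m^2\geq c\,m^2p^2-Cm$ on $(-a,a)$. For $p=O(m^{-1/2})$,
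\[ W-(1-a)^2m^2=\frac{\Xi^2m^2p^2}{a^2}-2a(1-a)\,m\,\varpi+O(m^{1/2}). \]
We subtract $(1-a)^2m^2$ from the operator, divide by $\Xi m$ and set $p=ay/\sqrt{\Xi m}$. By the min-max principle, the two lowest eigenvalues converge to those of $-\partial_y^2+y^2-2a(1-a)\varpi/\Xi$. This gives the stated asymptotics and a spectral gap of size $2\Xi m+o(m)$.

For complex $\varpi$ near $1$, the derivative $\partial_\varpi W=2(\hat K-\Theta')/(1-p^2)-8p$ is bounded by $Cm$. If $\delta$ is small, the lowest eigenvalue therefore continues to a simple holomorphic eigenvalue on the disc $|\varpi-1|\leq2\delta$, and $(\lambda-(1-a)^2m^2)/m$ is uniformly bounded there. Vitali's theorem extends the asymptotics from the real axis to the disc $|\varpi-1|\leq\delta$.
\end{proof}

\end{document}
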